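\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}

\title{Sharp volume distortion for quasiconformal flows\\
and Gehring's exponent for the linear dilatation in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small {\bf Abstract}.
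According to a conjecture of Gehring and Iwaniec--Martin, a quasiconformal
mapping in $\R^n$ with linear dilatation $H$ has derivatives in
$L^p_{\rm loc}$ for all $p<nH/(H-1)$. We show that this exponent is correct
to leading order as $H\to1$, in every dimension. For mappings generated by
quasiconformal flows of length $\log H$ we obtain the exact exponent for
every $H$, together with the sharp exponents of volume distortion and the
sharp Muckenhoupt class of the Jacobian. Both results follow from the
infinitesimal form of the conjecture, which we prove in all dimensions by
combining the $(n-1)$-Hessian equation with a Morse inequality.
Radial stretchings show that the estimates are sharp.}

\bigskip
\noindent{\small\emph{Key words and phrases}: Ahlfors operator, Hessian
equation, higher integrability, Jacobian, linear dilatation, Morse
inequality, Muckenhoupt weight, quasiconformal flow, radial stretching,
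volume distortion.}

\medskip
\noindent{\small Mathematics Subject Classification (2020):
Primary: 30C65; Secondary: 35J60, 42B37, 58E05.}

\section{Introduction}

This paper is concerned with the distortion of volume under quasiconformal
mappings in $\R^n$, $n\ge3$. For an invertible matrix $A$, let $H(A)$ be the
ratio of its largest to its smallest singular value. The \emph{linear
dilatation} $H(f)$ of a quasiconformal mapping $f$ is the essential supremum
of $H(Df)$.

For concentric balls, the distortion is governed by the conformal capacity
of annuli. If $f\colon\R^n\to\R^n$ is quasiconformal, $H(f)\le H$ and
$d\mu=J_f\,dx$, then the classical capacity estimates give
\begin{equation}\label{eq-balls}
 \frac1C\Bigl(\frac rR\Bigr)^{nH}\le\frac{\mu(B(x,r))}{\mu(B(x,R))}
 \le C\Bigl(\frac rR\Bigr)^{n/H},\qquad 0<r<R.
\end{equation}
In the language of Bj\"orn--Bj\"orn--Lehrb\"ack~\cite{BBL}, who use Jacobians
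of radial stretchings to construct admissible weights, $n/H$ and $nH$ belong
to the exponent sets $\underline{Q}(x)$ and $\overline{Q}(x)$ of $\mu$.
The stretchings $|x|^{1/H-1}x$ and $|x|^{H-1}x$ are extremal
in~\eqref{eq-balls}.

It is a long-standing question whether the same exponents are valid when the
smaller ball is replaced by an arbitrary measurable set. Let $p(n,H)$ be the
supremum of all $p$ such that every quasiconformal mapping $f$ of a domain
in $\R^n$ with $H(f)\le H$ belongs to $W^{1,p}_{\rm loc}$.
Gehring~\cite{Ge73} proved that $p(n,H)>n$. The conjecture that radial
stretchings are extremal, that is,
\begin{equation}\label{eq-conj}
 p(n,H)=\frac{nH}{H-1},
\end{equation}
goes back to Gehring~\cite{Ge73},~\cite{Ge86}; see
Iwaniec--Martin~\cite[Definition~1 and Conjecture~0.9]{IM}.
Our first result determines the leading term of $p(n,H)$ as $H\to1$.

\begin{thm}\label{thm-main}
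Let $n\ge3$. There is a constant $C=C(n)$ such that for all $H>1$,
\[
 \frac{n}{H-1}\bigl(1-C(H-1)^{1/5}\bigr)\le p(n,H)\le\frac{nH}{H-1}.
\]
In particular, $\lim_{H\to1}(H-1)p(n,H)=n$.
\end{thm}

For mappings generated by flows we get the exact exponents, however large
the distortion is. Let $\gap A$ denote the difference between the largest
and the smallest eigenvalue of $\frac12(A+A^T)$. If $f_t$, $0\le t\le1$, is
the flow of a smooth vector field $v_t$, then $\log H(f_1)$ is at most the
\emph{length} $\int_0^1\|{\gap Dv_t}\|_\infty\,dt$ of the flow. We write
$\F(H)$ for the class of homeomorphisms which are limits of such mappings
$f_1$ with length at most $\log H$, see Definition~\ref{def-flow}. Both of
the above stretchings belong to $\F(H)$.

\begin{thm}\label{thm-flow}
Let $n\ge3$, $H>1$ and $f\in\F(H)$.
\begin{enumerate}
\item[\textup{(a)}] For every $s>H$ there is $C=C(n,H,s)$ such that
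\begin{equation}\label{eq-volume}
 \frac1C\biggl(\frac{|E|}{|B|}\biggr)^{s}\le\frac{|f(E)|}{|f(B)|}
 \le C\biggl(\frac{|E|}{|B|}\biggr)^{1/s}
\end{equation}
for all balls $B$ and all measurable sets $E\subset B$.
\item[\textup{(b)}] The Jacobian $J_f$ satisfies the reverse H\"older
inequality with every exponent $1<q<H/(H-1)$. In particular,
$f\in W^{1,p}_{\rm loc}$ for $1\le p<nH/(H-1)$.
\item[\textup{(c)}] The Jacobian $J_f$ is an $A_p$ weight for every $p>H$.
\end{enumerate}
Moreover, \textup{(a)} fails in general for $s<H$, \textup{(b)} for
$q=H/(H-1)$, and \textup{(c)} for $p=H$.
\end{thm}

Both theorems rest on the following estimate, which is the infinitesimal
form of~\eqref{eq-conj}. Here $\fint$ denotes the mean value.

\begin{thm}\label{thm-div}
Let $n\ge3$ and $k>0$. Assume that $v\in W^{1,1}(\R^n;\R^n)$ vanishes
outside a ball $B$ and that $\gap Dv\le k$ a.e. Then
\begin{equation}\label{eq-div}
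 \fint_B\exp\biggl(\frac{\theta\Div v}{k}\biggr)\,dx
 \le\frac{e^{3n}}{1-\theta}\qquad\text{for } 0<\theta<1.
\end{equation}
\end{thm}

The range of $\theta$, the rate of blow-up as $\theta\to1$ and the
exponential dependence on $n$ in~\eqref{eq-div} are all best possible.
We emphasize that we do not prove~\eqref{eq-conj} for a fixed $H>1$. For
arbitrary mappings our result is only asymptotically sharp, and the length
in Theorem~\ref{thm-flow} may exceed $\log H(f)$.

We next compare these theorems with earlier work. In the plane,
\eqref{eq-conj} is due to Astala~\cite{As}. There every quasiconformal
mapping is generated by a flow without loss of dilatation, and
Gehring--Reich~\cite{GR} had used this to reduce area distortion to an
infinitesimal inequality. Theorem~\ref{thm-div} is an $n$-dimensional
counterpart of the sharp form of that inequality. Quasiconformal flows in
$\R^n$ were introduced by Ahlfors~\cite{Ah} and Reimann~\cite{Rei}. That
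$p(n,H)\ge c(n)/(H-1)$ for some $c(n)>0$ is a theorem of
Reshetnyak~\cite{Res}.

Very recently, Agazzi et al.~\cite{Ag} determined the $L^p$ norm of the
Beurling--Ahlfors transform. Building on their method,
Huang--Bian--Li~\cite{HBL} obtained the sharp exponent $nK/(K-1)$ under the
bound $|Df|^n\le KJ_f$ on the \emph{outer} dilatation. For $n\ge3$ this
hypothesis is stronger than $H(f)\le K$. For instance, the matrix
$\operatorname{diag}(H,1,\dots,1)$ has outer dilatation $H^{n-1}$. Their
exponent thus gives
\[
 p(n,H)\ge\frac{n}{1-H^{1-n}}\qquad\text{and}\qquad
 \liminf_{H\to1}\,(H-1)p(n,H)\ge\frac{n}{n-1},
\]
which falls short of the true limit by the factor $n-1$. For flows it gives
Theorem~\ref{thm-flow}\,(b) with $H^{n-1}$ in place of $H$.

Our proofs do not use the truncation method of \cite{Ag} and \cite{HBL}.
We argue by duality. Given a density $w$, we solve the Hessian equation
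$\sigma_{n-1}(D^2\psi)=nw$ and test $Dv$ against the symmetric and
divergence-free matrix field $\cof D^2\psi$. This turns a problem about
arbitrary vector fields into a problem about the Hessian of one function,
where Morse theory is available. The use of Morse theory to estimate Hessian
determinants is due to \v{S}ver\'ak~\cite{Sv}. It was recently applied to the
Burkholder function by Guerra~\cite{Gu} and, with boundary terms, to sharp
maximum estimates by Chen--Trudinger--Wang~\cite{CTW}. Integration of such
inequalities over a scale parameter appears in
Baernstein--Montgomery-Smith~\cite{BM}.

The paper is organized as follows. Section~\ref{sect-not} contains notation.
The test fields are constructed in Section~\ref{sect-hess}, and in
Section~\ref{sect-div} we prove Theorem~\ref{thm-div} and its local versions.
Flows are treated in Section~\ref{sect-flow}. In Section~\ref{sect-back} we
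collect, with proofs, the facts about nearly conformal mappings needed for
the lower bound in Theorem~\ref{thm-main}, which is obtained in
Section~\ref{sect-lower}. All the sharpness assertions are verified in
Section~\ref{sect-sharp}.

\section{Notation and quasiconformal flows}\label{sect-not}

From now on $n\ge3$. Unless otherwise stated, $C$ and $c$ denote positive
constants depending only on $n$. Cubes have sides parallel to the axes,
$\ell(Q)$ is the side length of $Q$, and $\la Q$ is the concentric cube with
side length $\la\ell(Q)$. Note that $P\subset Q$ implies $\la P\subset\la Q$
for $\la\ge1$. We write $u_Q=\fint_Qu\,dx$.

For matrices, $|A|$ is the operator norm and $\langle A,B\rangle=\tr A^TB$.
A matrix is \emph{conformal} if it is a nonnegative multiple of a rotation.
The function
\[
 \gap A=\max_{|\xi|=|\zeta|=1}(A\xi\cdot\xi-A\zeta\cdot\zeta)
\]
is a seminorm, and $\gap A\le2|A|$. With
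$SA=\frac12(A+A^T)-\frac1n(\tr A)I$ we have
\[
 |SA|\le\gap A\qquad\text{and}\qquad\gap(A-SA)=0.
\]
If $I+Y$ is invertible, then
\begin{align}
 \gap Y&\le\log H(I+Y)+C|Y|^2,\label{eq-lin1}\\
 \log|I+Y|&\le\frac{\tr Y}{n}+\gap Y+\frac{|Y|^2}{2}.\label{eq-lin2}
\end{align}
Both follow from $(I+Y)^T(I+Y)=I+(Y+Y^T)+Y^TY$. This is immediate
for~\eqref{eq-lin2}. For $|Y|\le\frac14$, the identity shows that the
logarithms of the singular values of $I+Y$ differ by at most $C|Y|^2$ from
the eigenvalues of $\frac12(Y+Y^T)$, while \eqref{eq-lin1} is trivial for
$|Y|>\frac14$.

We use Morrey's inequality in the following form. If $X$ is a matrix and
$x,y$ belong to a cube $Q$, then
\begin{equation}\label{eq-morrey}
 |u(x)-u(y)-X(x-y)|\le C\ell(Q)\biggl(\fint_Q|Du-X|^{2n}\,dx\biggr)^{1/2n}.
\end{equation}

A homeomorphism $f\in W^{1,n}_{\rm loc}$ between domains in $\R^n$ is
\emph{quasiconformal} if $|Df|^n\le KJ_f$ a.e.\ for some $K$. Then $J_f>0$
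a.e.\ and $|f(E)|=\int_EJ_f\,dx$. The outer and inner dilatations of $f$ are
at most $H(f)^{n-1}$. We refer to V\"ais\"al\"a~\cite{Va} for the basic
theory.

\begin{deff}\label{def-flow}
Let $v\colon[0,1]\times\R^n\to\R^n$ be smooth with compact support, write
$v_t=v(t,\cdot)$, and let $f_t$ solve $\partial_tf_t=v_t\circ f_t$,
$f_0(x)=x$. We call $f_t$ a \emph{smooth flow} of \emph{length}
\[
 \int_0^1k(t)\,dt,\qquad\text{where } k(t)=\sup_{\R^n}\gap Dv_t.
\]
The class $\F(H)$ consists of all homeomorphisms of $\R^n$ which are locally
uniform limits of time-one mappings $f_1$ of smooth flows of length at most
$\log H$.
\end{deff}

For $\xi\ne0$ we have $\partial_t\log|Df_t\xi|=Dv_t(f_t)\zeta\cdot\zeta$,
where $\zeta=Df_t\xi/|Df_t\xi|$. Hence $H(f_t)\le H$ along a smooth flow of
length at most $\log H$. The mappings in $\F(H)$ are therefore quasiconformal,
with outer dilatation at most $H^{n-1}$.

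\section{Estimates for the Hessian equation}\label{sect-hess}

In this section $B$ is the unit ball and $m=n-1$. For a symmetric matrix $X$,
we let $a_1\ge\dots\ge a_n$ be its eigenvalues, $\sigma_j(X)$ their $j$th
elementary symmetric function, and $\tr X_+$ the sum of the positive ones.
Our goal is the following result.

\begin{prop}\label{prop-test}
Let $w\in C^\infty(\overline B)$ be positive with $\fint_Bw\,dx=1$. Then there
is a smooth symmetric matrix field $T$ on $\overline B$, with divergence-free
rows, such that $\tr T=nw$ and
\begin{equation}\label{eq-test}
 \theta\fint_B\tr T_+\,dx\le\fint_Bw\log w\,dx+\log\frac1{1-\theta}+3n
 \qquad\text{for } 0<\theta<1.
\end{equation}
\end{prop}

We need two lemmas. For $t>0$, put
\[
 P_X(t)=\begin{cases}\det(X-tI),&\text{if } t<a_{n-1},\\
 0,&\text{otherwise}.\end{cases}
\]
The first lemma is a boundary Morse inequality of the kind used in
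\cite[Section~3]{CTW}.

\begin{lem}\label{lem-morse}
Let $\psi\in C^\infty(\overline B)$ vanish on $\partial B$, and let $h$ be its
outer normal derivative. Then for every $t>0$,
\begin{align}
 \fint_B\det(D^2\psi-tI)\,dx&=\fint_{\partial B}(h-t)^n\,dS,\label{eq-null}\\
 \fint_BP_{D^2\psi}(t)\,dx&\le\fint_{\partial B}(h-t)_+^n\,dS.\label{eq-morse}
\end{align}
\end{lem}

\begin{proof}
Let $\Phi(x)=\nabla\psi(x)-tx$, so that $\Phi(x)=(h(x)-t)x$ on $\partial B$.
If $x,e_1,\dots,e_m$ is a positive orthonormal basis, then
$\det(\Phi,\partial_{e_1}\Phi,\dots,\partial_{e_m}\Phi)=(h-t)^n$ at $x$.
Stokes' theorem thus gives
$\int_B\det D\Phi\,dx=\frac1n\int_{\partial B}(h-t)^n\,dS$. This
is~\eqref{eq-null}, since $\partial B$ has area $n|B|$.

For~\eqref{eq-morse} we use the Morse inequalities on manifolds with
boundary, see Morse--Van Schaack~\cite{MS} or Laudenbach~\cite{La}. Assume
that $F\in C^\infty(\overline B)$ has no critical points on $\partial B$, and
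that $F$ and $F|_{\partial B}$ have only nondegenerate critical points. Let
$M_j$ be the number of critical points of $F$ of index $j$, and let $M_j'$ be
the number of critical points of $F|_{\partial B}$ of index $j$ at which the
outer normal derivative of $F$ is negative. Since $\overline B$ is connected,
\begin{equation}\label{eq-count}
 (M_0+M_0')-(M_1+M_1')\le1.
\end{equation}

Almost every $y\in\R^n$ is a nonzero regular value of $\Phi$ outside
$\Phi(\partial B)$. For such $y$ we apply~\eqref{eq-count} to
\[
 F(x)=\psi(x)-\tfrac12t|x|^2-y\cdot x.
\]
On $\partial B$ this function equals $-\frac12t-y\cdot x$. Its only critical
points there are the minimum $e=y/|y|$ and the maximum $-e$, and the latter
has index $n-1\ge2$. Hence $M_1'=0$. The outer normal derivative of $F$ at
$e$ is $h(e)-t-|y|\ne0$. Consequently,
\[
 M_0(y)-M_1(y)\le\begin{cases}1,&\text{if } |y|<h(y/|y|)-t,\\
 0,&\text{otherwise}.\end{cases}
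\]
The integral of the right-hand side over $\R^n$ is
$\frac1n\int_{\partial B}(h-t)_+^n\,dS$. An invertible matrix $X-tI$ has index
$0$ or $1$ exactly when $t<a_{n-1}$, and its determinant is then positive or
negative, respectively. By the area formula for $\Phi$, the integral of the
left-hand side is therefore $\int_BP_{D^2\psi}(t)\,dx$.
\end{proof}

Let $\Gamma$ be the cone of symmetric matrices with
$\sigma_1,\dots,\sigma_{n-1}>0$. For $X\in\Gamma$, the polynomial
$\det(X+tI)$ has positive derivative for $t\ge0$. It thus has at most one
nonnegative root, counted with multiplicity, and so $a_{n-1}>0$. We write
\[
 \sigma=\sigma_{n-1}(X)=\tr\cof X\qquad\text{and}\qquad
 \Pi=\Pi(X)=a_1\cdots a_{n-1}.
\]
As $P_X(t)=\det X-\sigma t+O(t^2)$ for small $t$, we can define
\[
 U(X)=\int_0^\infty\bigl(P_X(t)-\det X+\sigma t\chi_{(0,1)}(t)\bigr)
 \frac{dt}{t^2}.
\]

\begin{lem}\label{lem-alg}
For $X\in\Gamma$ and $h>0$ we have
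\begin{align}
 mU(X)&\ge n\Pi-\sigma\log\Pi+m(\log m-1)\sigma,\label{eq-U1}\\
 mU(hI)&\le nh^m\bigl(1-\log h^m+m\log m+\tfrac12m\bigr).\label{eq-U2}
\end{align}
\end{lem}

\begin{proof}
Let
\[
 \beta=\sum_{i=1}^m\frac1{a_i},\qquad b_i=\frac1{\beta a_i}
 \qquad\text{and}\qquad q(\tau)=\prod_{i=1}^m(1-b_i\tau)_+.
\]
Then $\sigma=\Pi(1+\beta a_n)$ and $P_X(t)=\Pi(a_n-t)q(\beta t)$. Hence
\[
 \beta\det X=\sigma-\Pi\qquad\text{and}\qquad
 \beta P_X(\tau/\beta)=(\sigma-\Pi-\Pi\tau)q(\tau).
\]
The substitution $\tau=\beta t$ now gives
\begin{equation}\label{eq-U}
 U(X)=\sigma(I_1+\log\beta)+\Pi I_2,
\end{equation}
where
\[
 I_1=\int_0^\infty\bigl(q(\tau)-1+\tau\chi_{(0,1)}(\tau)\bigr)
 \frac{d\tau}{\tau^2}\qquad\text{and}\qquad
 I_2=\int_0^\infty\bigl(1-(1+\tau)q(\tau)\bigr)\frac{d\tau}{\tau^2}.
\]
The numbers $b_i$ are positive with sum $1$. This and the
arithmetic--geometric mean inequality show that
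\[
 (1-\tau)_+\le q(\tau)\le q_0(\tau):=\Bigl(1-\frac\tau m\Bigr)_+^m
 \le e^{-\tau}.
\]
In particular, $-1\le I_1\le\frac12$. Moreover,
\[
 \frac{1-(1+\tau)q_0(\tau)}{\tau^2}
 =\frac{d}{d\tau}\,\frac{(1-\tau/m)_+^{n}-1}{\tau},
\]
and therefore $I_2\ge n/m$, with equality if $q=q_0$. Finally,
$\beta\ge m\Pi^{-1/m}$. Inserting these bounds into~\eqref{eq-U}
yields~\eqref{eq-U1}. For $X=hI$ we have $q=q_0$, $\beta=m/h$, $\Pi=h^m$ and
$\sigma=nh^m$, which gives~\eqref{eq-U2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-test}]
By Caffarelli--Nirenberg--Spruck~\cite{CNS}, there is
$\psi\in C^\infty(\overline B)$ such that
\[
 D^2\psi\in\Gamma\ \text{ and }\ \sigma_{n-1}(D^2\psi)=nw\quad
 \text{in }\overline B,\qquad\psi=0\quad\text{on }\partial B.
\]
Since $\Delta\psi>0$, Hopf's lemma shows that the outer normal derivative $h$
of $\psi$ is positive. Let $T=\cof D^2\psi$. This field is symmetric, has
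trace $nw$, and is divergence-free by the Piola identity. Its eigenvalues are
$\prod_{j\ne i}a_j$, $i=1,\dots,n$. If $a_n\ge0$, they are all nonnegative,
and if $a_n<0$, then the only positive one is $\Pi=\Pi(D^2\psi)$. Thus
\begin{equation}\label{eq-Tplus}
 \tr T_+\le\Pi+nw.
\end{equation}

Comparing the coefficients of $1$ and $t$ in~\eqref{eq-null}, we see that
\[
 \fint_B\det D^2\psi\,dx=\fint_{\partial B}h^n\,dS\qquad\text{and}\qquad
 n=\fint_B\sigma_{n-1}(D^2\psi)\,dx=\fint_{\partial B}nh^m\,dS.
\]
Together with~\eqref{eq-morse} and $P_{hI}(t)=(h-t)^n_+$, this implies that
\[
 \fint_BU(D^2\psi)\,dx\le\fint_{\partial B}U(hI)\,dS.
\]
Here Fubini's theorem applies because $D^2\psi$ is bounded, while $a_{n-1}$
and $h$ are bounded away from zero. Since $h^m$ has mean value $1$, Jensen's
inequality gives $\fint_{\partial B}h^m\log h^m\,dS\ge0$.
Lemma~\ref{lem-alg} then yields, after division by $n$,
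\begin{equation}\label{eq-Pi}
 \fint_B\Pi\,dx\le\fint_Bw\log\Pi\,dx+1+\frac{3m}2.
\end{equation}
The inequality $\log s\le s-1$ with $s=(1-\theta)\Pi/w$ shows that
\[
 w\log\Pi\le w\log w+w\log\frac1{1-\theta}+(1-\theta)\Pi-w.
\]
We insert this into~\eqref{eq-Pi}, absorb the term $(1-\theta)\Pi$ on the
left, and use~\eqref{eq-Tplus} to obtain~\eqref{eq-test}.
\end{proof}

\section{Exponential integrability of the divergence}\label{sect-div}

\begin{proof}[Proof of Theorem~\ref{thm-div}]
Since $\gap$ is a seminorm, mollification preserves the bound
$\gap Dv\le k$. By Fatou's lemma and scaling, we may thus assume that $B$ is
the unit ball and $v\in C_0^\infty(B;\R^n)$. Let
\[
 u=\frac{\theta\Div v}{k},\qquad Z=\fint_Be^u\,dx\qquad\text{and}\qquad
 w=\frac{e^u}{Z},
\]
and let $T$ be given by Proposition~\ref{prop-test}. Write
$\frac12(Dv+Dv^T)=\la I-Y$, where $\la(x)$ is the largest eigenvalue of the
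left-hand side. Then $0\le Y\le kI$, and hence
$\langle T,Y\rangle\le k\tr T_+$. As $T$ is symmetric and divergence-free,
and $\Div v\le n\la$, we get
\[
 0=\int_B\langle T,Dv\rangle\,dx
 =\int_B(nw\la-\langle T,Y\rangle)\,dx
 \ge\int_B(w\Div v-k\tr T_+)\,dx.
\]
It now follows from~\eqref{eq-test} and $\log w=u-\log Z$ that
\[
 \fint_Bwu\,dx\le\theta\fint_B\tr T_+\,dx
 \le\fint_Bwu\,dx-\log Z+\log\frac1{1-\theta}+3n.
\]
This is~\eqref{eq-div}.
\end{proof}

A single cutoff would multiply $k$ by a constant and destroy the sharp
exponent. We avoid this by averaging cutoffs over many scales.

\begin{lem}\label{lem-local}
Let $Q$ be the unit cube centred at the origin, let $N\ge1$ be an integer,
and let $b,k\ge1$. Let $v$ be Lipschitz on $2^NQ$ with $\gap Dv\le k$ a.e.
Assume that for $j=1,\dots,N$ there are affine mappings $g_j$ such that
\[
 \gap Dg_j=0,\qquad|Dg_j|\le bN\qquad\text{and}\qquad
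 |v-g_j|\le2^jb\quad\text{on } 2^jQ.
\]
Then, with $\kappa=k+8b/N$,
\[
 \int_Q\exp\biggl(\frac{\theta\Div v}{\kappa}\biggr)\,dx
 \le\frac{e^{CbN}}{1-\theta}\qquad\text{for } 0<\theta<1.
\]
\end{lem}

\begin{proof}
Choose Lipschitz functions $0\le\eta_j\le1$ with $\eta_j=1$ on $2^{j-1}Q$,
$\eta_j=0$ outside $2^jQ$ and $|\nabla\eta_j|\le2^{2-j}$. Put
\[
 \tilde v=\frac1N\sum_{j=1}^N\eta_j(v-g_j).
\]
At almost every point, at most one of the gradients $\nabla\eta_j$ is
nonzero. Hence $\gap D\tilde v\le\kappa$ a.e. In $Q$ we have
$\Div v\le\Div\tilde v+nbN$. It remains to apply Theorem~\ref{thm-div} to
$\tilde v$ in the ball $B(0,2^N\sqrt n)$.
\end{proof}

\begin{prop}\label{prop-JN}
Let $v\in C_0^\infty(\R^n;\R^n)$ with $\gap Dv\le k$, where $k>0$, and let
$0<\theta<1$. Then for every cube $Q$,
\[
 \fint_Q\exp\biggl(\frac{\theta\,|\Div v-(\Div v)_Q|}{k}\biggr)\,dx
 \le C(n,\theta).
\]
\end{prop}

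\begin{proof}
We may assume that $k=1$ and that $Q$ is the unit cube centred at the origin.
The operator
\begin{equation}\label{eq-lame}
 2\Div SDv=\Delta v+\Bigl(1-\frac2n\Bigr)\nabla\Div v
\end{equation}
is elliptic. Thus $Dv$ is obtained from $SDv$ by a Fourier multiplier which is
homogeneous of degree zero and smooth outside the origin. Such operators map
$L^\infty$ to BMO (see Stein~\cite[Chapter~IV]{St}), and so
$\|Dv\|_{\rm BMO}\le C$.

Subtract from $v$ the linear mapping with matrix $(Dv)_Q-S(Dv)_Q$. This
changes neither $\gap Dv$ nor the BMO norm, and afterwards $(\Div v)_Q=0$ and
$|(Dv)_Q|\le1$. The averages $X_j=(Dv)_{2^jQ}$, $j\ge1$, then satisfy
$|X_j|\le Cj$ and $|SX_j|\le1$. By the John--Nirenberg inequality
and~\eqref{eq-morrey}, the mappings $g_j(x)=v(0)+(X_j-SX_j)x$ satisfy the
assumptions of Lemma~\ref{lem-local} for every $N$, with $b=b(n)$. Choose $N$
so large that $\theta\kappa<1$, and apply that lemma to $v$ and $-v$, with
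$\theta\kappa$ in place of $\theta$.
\end{proof}

\section{Volume distortion for flows}\label{sect-flow}

We now integrate Proposition~\ref{prop-JN} in time, following the planar
argument of Gehring--Reich~\cite{GR}.

\begin{proof}[Proof of Theorem~\ref{thm-flow}\,\textup{(a)--(c)}]
Choose $0<\theta<1$ so that $s=H^{1/\theta}$. In this proof, constants may
depend on $n$, $H$ and $s$. First let $f_t$ be a smooth flow of length at
most $\log H$. By Proposition~\ref{prop-JN} and Jensen's inequality, every
subset $G$ of a cube $Q$ with $|G|>0$ satisfies
\begin{equation}\label{eq-mean}
 \biggl|\fint_G\Div v_t\,dx-(\Div v_t)_Q\biggr|
 \le\frac{k(t)}{\theta}\biggl(\log\frac{|Q|}{|G|}+C\biggr).
\end{equation}
Let $E\subset B$ with $|E|>0$, and put $y(t)=\log(|f_t(B)|/|f_t(E)|)\ge0$.
Then
\[
 y'(t)=\fint_{f_t(B)}\Div v_t\,dx-\fint_{f_t(E)}\Div v_t\,dx.
\]
Since $H(f_t)\le H$, the mappings $f_t$ are uniformly quasisymmetric. Hence
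$f_t(B)$ lies in a cube $Q_t$ with $|Q_t|\le C|f_t(B)|$. Using
\eqref{eq-mean} in $Q_t$, for both $f_t(B)$ and $f_t(E)$, we find a constant
$C'$ such that
\[
 |y'(t)|\le\frac{k(t)}{\theta}(y(t)+C').
\]
Integration gives $s^{-1}(y(0)+C')\le y(1)+C'\le s(y(0)+C')$, which
proves~\eqref{eq-volume} for $f_1$.

A general $f\in\F(H)$ is a locally uniform limit of such mappings $f^{(j)}$.
They are bounded in $W^{1,n}_{\rm loc}$, so their Jacobians converge to $J_f$
in the sense of distributions. By~\eqref{eq-volume} these Jacobians are
locally uniformly integrable, and thus the convergence is weak in
$L^1_{\rm loc}$. Hence $|f^{(j)}(E)|\to|f(E)|$ for every bounded measurable
set $E$, and (a) follows.

Finally, let $\la>0$ and apply~\eqref{eq-volume} to the subsets of $B$ where
$J_f>\la(J_f)_B$ and where $J_f<(J_f)_B/\la$. It follows that their measures
are at most
\[
 C\la^{-s/(s-1)}|B|\qquad\text{and}\qquad C\la^{-1/(s-1)}|B|,
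\]
respectively. As $s>H$ is arbitrary and $|Df|^n\le H^{n-1}J_f$, integration
in $\la$ gives (b) and (c).
\end{proof}

\section{Background results on nearly conformal mappings}\label{sect-back}

To apply Lemma~\ref{lem-local} to a mapping with $H(f)\le e^\de$, we need to
know that the mean oscillation of $Df$ is of order $\de$. The two results in
this section are versions of theorems of Gurov--Reshetnyak~\cite{GuRe} and
Reshetnyak~\cite{Res}. We prove them in the form in which they will be used.

\begin{lem}\label{lem-GR}
There is $b_0=b_0(n)>0$ with the following property. Let $0<b\le b_0$, and let
$F$ be an integrable matrix function on a cube $Q$ such that $F_Q\ne0$ and
$\fint_P|F-F_P|\,dx\le b|F_P|$ for all dyadic subcubes $P$ of $Q$. Then there
are sets $G_j\subset Q$, $j\ge1$, with $|G_j|\le2^{-j}|Q|$, such that
\begin{equation}\label{eq-GR1}
 |F_P-F_Q|\le\bigl((1+2^{n+1}b)^j-1\bigr)|F_Q|
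\end{equation}
for every dyadic subcube $P\not\subset G_j$. Moreover,
\begin{equation}\label{eq-GR2}
 \biggl(\fint_Q|F-F_Q|^{2n}\,dx\biggr)^{1/2n}\le Cb|F_Q|.
\end{equation}
\end{lem}

\begin{proof}
Let $\gamma=2^{n+1}b$, and take $b_0$ so small that
$(1+\gamma)^{2n}\le\frac32$. Select the maximal dyadic cubes $P\subset Q$ with
$\fint_P|F-F_Q|\,dx>2b|F_Q|$. They cover at most half of $Q$. By maximality,
$|F_P-F_Q|\le\gamma|F_Q|$ holds for these cubes, and it also holds for all
dyadic cubes not contained in any of them. Repeat the selection in each
selected cube, and let $G_j$ be the union of the $j$th generation. This
gives~\eqref{eq-GR1}. It follows that
$|F-F_Q|\le j\gamma(1+\gamma)^j|F_Q|$ a.e.\ outside $G_j$, and summation over
$j$ yields~\eqref{eq-GR2}.
\end{proof}

For a quasiconformal mapping $f$, we write
\[
 A_Q=(Df)_Q\qquad\text{and}\qquad
 \omega(Q)=\frac1{|A_Q|}\fint_Q|Df-A_Q|\,dx,
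\]
with $\omega(Q)=\infty$ if $A_Q=0$. If $H(f)\le e^\de$, then $Df$ is a.e.\
within distance $\de|Df|$ of a conformal matrix. Averaging shows that $A_Q$
is within distance $(\omega(Q)+\de+\de\omega(Q))|A_Q|$ of a conformal matrix
$R$. When $\omega(Q)$ and $\de$ are small, we can thus replace $f$ by
$R^{-1}f$ and assume that
\begin{equation}\label{eq-normal}
 |A_Q-I|\le C(\omega(Q)+\de).
\end{equation}
This normalization affects neither $H(f)$ nor $\omega$.

\begin{prop}\label{prop-stab}
There are $\de_0,C_0>0$, depending only on $n$, such that the following holds.
If $f$ is quasiconformal in $\Omega$ and $H(f)\le e^\de$, where
$0<\de\le\de_0$, then every point in $\Omega$ has a neighbourhood in which all
cubes $P$ satisfy $A_P\ne0$ and
\begin{equation}\label{eq-stab}
 \biggl(\fint_P|Df-A_P|^{2n}\,dx\biggr)^{1/2n}\le C_0\de|A_P|.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. For every $b>0$ there are $\de_1>0$ and $\tau>1$, depending only
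on $n$ and $b$, such that $\omega(Q)\le b$ if $\de\le\de_1$ and
$\tau Q\subset\Omega$.}

Otherwise there are quasiconformal mappings $f_j$ on $jQ$, where $Q$ is the
unit cube centred at the origin, with $H(f_j)\to1$, $f_j(0)=0$, $|f_j(e_1)|=1$
and $\omega(Q)>b$. By compactness (\cite[Sections~19--21 and~37]{Va}) and
Liouville's theorem, a subsequence converges locally uniformly to a rotation
$R$. Then
\[
 \limsup_{j\to\infty}\int_Q|Df_j|^n\,dx
 \le\limsup_{j\to\infty}H(f_j)^{n-1}|f_j(Q)|\le1.
\]
Hence $Df_j\to R$ weakly in $L^2(Q)$, and
$\limsup_j\int_Q\langle Df_j,Df_j\rangle\,dx\le n=\langle R,R\rangle$.
The convergence is therefore strong, which contradicts $\omega(Q)>b$.

\emph{Step 2. There are $\la,b_1\in(0,\frac12)$ and $C_1\ge1$, depending only
on $n$, such that if $\de\le b\le b_1$ and $\omega(P)\le b$ for all cubes
$P\subset Q$, then $\omega(\la Q)\le\frac12b+C_1\de$.}

We may assume that $\ell(Q)=1$ and that \eqref{eq-normal} holds. Let
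$u(x)=f(x)-x$. By Lemma~\ref{lem-GR}, $\|Du\|_{L^4(Q)}\le Cb$, and so
\eqref{eq-lin1} gives $\|SDu\|_{L^2(Q)}\le C(\de+b^2)$. Integration by parts
in~\eqref{eq-lame} shows that
$\int_Q\langle Dz,Dz\rangle\,dx\le2\int_Q\langle SDz,SDz\rangle\,dx$ for
$z\in W^{1,2}_0(Q;\R^n)$. By the Lax--Milgram lemma, there is thus such a $z$
with
\[
 \Div SD(u-z)=0\qquad\text{and}\qquad\|Dz\|_{L^2(Q)}\le C(\de+b^2).
\]
Interior estimates for the constant coefficient elliptic
operator~\eqref{eq-lame} give $|D^2(u-z)|\le Cb$ in $\frac12Q$. Hence
\[
 \fint_{\la Q}|Df-A_{\la Q}|\,dx\le C\la b+C\la^{-n/2}(\de+b^2)
 \qquad\text{and}\qquad|A_{\la Q}|\ge1-C\la^{-n}b.
\]
It suffices to choose first $\la$ and then $b_1\le b_0$ small enough.

\emph{Step 3.} Take $\de_1$ and $\tau$ from Step~1 with $b=b_1$, and let
$\de\le\de_0:=\min\{\de_1,b_1/3C_1\}$. Let $\omega_j$ be the maximum of $\de$
and $\sup\{\omega(Q):\la^{-j}\tau Q\subset\Omega\}$. Then $\omega_j\le b_1$
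for all $j\ge0$, and Step~2 gives $\omega_{j+1}\le\frac12\omega_j+C_1\de$.
Thus $\omega_j\le3C_1\de$ for some $j$, and \eqref{eq-stab} follows
from~\eqref{eq-GR2}.
\end{proof}

\section{The lower bound for Gehring's exponent}\label{sect-lower}

The idea is to regard $(f(x)-x)/\de$ as a vector field with gap essentially
at most $1$. This is only legitimate as long as $Df$ stays close to the
identity. We therefore stop before the averages of $Df$ have moved too far,
and start again in the stopping cubes.

\begin{lem}\label{lem-stop}
For every sufficiently small $\de>0$ there are an integer $N\ge1$ and an
exponent
\[
 p\ge\frac n\de(1-C\de^{1/5}),
\]
depending only on $n$ and $\de$, with the following property. Let $f$ be
quasiconformal in a neighbourhood of the closure of $2^{N+2}Q$, with
$H(f)\le e^\de$, and assume that \eqref{eq-stab} holds for all cubes
$P\subset2^{N+2}Q$. Then there is a family $\Sc$ of nonoverlapping subcubes of
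$Q$ such that $|Df|\le2|A_Q|$ a.e.\ in $Q\setminus\bigcup\Sc$,
\begin{equation}\label{eq-stop}
 \sum_{P\in\Sc}|P|\le\tfrac12|Q|\qquad\text{and}\qquad
 \sum_{P\in\Sc}|P|\,|A_P|^p\le\tfrac12|Q|\,|A_Q|^p.
\end{equation}
\end{lem}

\begin{proof}
Let $N=\lfloor\de^{-1/5}\rfloor$ and $L=\Lambda N^2$, where
$\Lambda=\Lambda(n)\ge1$ will be chosen at the end. The constants $C$ and $c$
in this proof are independent of $\Lambda$. We take $\de$ small, depending on
$n$ and $\Lambda$, so that in particular
\[
 \de L^2\le\frac{\Lambda^2}{N}\le1\qquad\text{and}\qquad\de L\le\frac14.
\]
We may assume that $Q$ is the unit cube centred at the origin and,
by~\eqref{eq-normal}, that $|A_Q-I|\le C\de$. Put
\[
 u(x)=\frac{f(x)-x}{\de}\qquad\text{and}\qquad X_P=(Du)_P,
\]
so that $A_P=I+\de X_P$ and $|X_Q|\le C$. All cubes below lie in $2^{N+2}Q$.

\emph{Step 1. Averages.}
By~\eqref{eq-lin1} we have $\gap Du\le1+C\de|Du|^2$ a.e. Together
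with~\eqref{eq-stab}, this shows that
\begin{equation}\label{eq-av1}
 \biggl(\fint_P|Du-X_P|^{2n}\,dx\biggr)^{1/2n}\le C\quad\text{and}\quad
 \gap X_P\le1+C\de L^2,\qquad\text{if } |X_P|\le2L.
\end{equation}
Next, let $P'\subset P$ with $\ell(P)\le2^{N+2}\ell(P')$. Join these cubes by
a nested chain of $N+2$ steps, in each of which the side length is at most
doubled. Then \eqref{eq-stab} gives
\[
 |A_P-A_{P'}|\le\bigl((1+2^nC_0\de)^{N+2}-1\bigr)|A_P|\le CN\de|A_P|.
\]
Since $N\de$ is small, we conclude for such cubes that
\begin{equation}\label{eq-av2}
 |X_P-X_{P'}|\le CN\le\tfrac14L,\qquad\text{if }\min\{|X_P|,|X_{P'}|\}\le2L.
\end{equation}
Comparing both $Q$ and $P$ with $2^{N+2}Q$, we get in particular
\begin{equation}\label{eq-av3}
 |X_P|\le CN\le L,\qquad\text{if }\ell(P)\ge1.
\end{equation}

\emph{Step 2. Stopping cubes.}
Let $\mathcal D$ consist of the integer translates of $Q$ which meet $2^NQ$,
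together with their dyadic subcubes. Call $P\in\mathcal D$ \emph{good} if
$|X_{P'}|\le L$ for all $P'\in\mathcal D$ with $P'\supset P$. The unit cubes
in $\mathcal D$ are good by~\eqref{eq-av3}. Let $\Sc$ be the family of maximal
dyadic subcubes of $Q$ which are not good. By~\eqref{eq-av2},
\[
 L<|X_P|\le2L\qquad\text{for } P\in\Sc.
\]
Almost everywhere in $Q\setminus\bigcup\Sc$ we have $|Du|\le L$, and thus
$|Df|\le2|A_Q|$. Every $P\in\Sc$ satisfies $|A_P-A_Q|>\frac12\de L$. We apply
Lemma~\ref{lem-GR} to $F=Df$ with $b=C_0\de$ and $j=\lfloor cL\rfloor$. If $c$
is small, then the right-hand side of~\eqref{eq-GR1} is at most
$\frac12\de L$, and so $P\subset G_j$. Hence
\begin{equation}\label{eq-small}
 \sum_{P\in\Sc}|P|\le2e^{-cL}\le\tfrac12.
\end{equation}

\emph{Step 3. A vector field with small gap.}
We mollify $u$ with a variable radius, as in M\"uller~\cite{Mu}. Fix
$0<\eps<1$, and for $x\in2^NQ$ let
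\[
 \rho(x)=\frac1N\min\{\ell(P)+\dist(x,P):P\text{ is good and }\ell(P)\ge\eps\}.
\]
This function is $1/N$-Lipschitz and $\eps/N\le\rho\le1/N$. Since the parent
of a cube in $\Sc$ is good,
\begin{equation}\label{eq-rho}
 \rho\le2\ell(P)/N\quad\text{on }\overline P,\qquad
 \text{if } P\in\Sc\text{ and }\ell(P)\ge\eps.
\end{equation}

Let $Q_x=x+\rho(x)Q$. We claim that $|X_{Q_x}|\le2L$. To see this, put
$r=N\rho(x)\le1$. A cube realizing the minimum in the definition of $\rho(x)$
is contained in a good cube $P'$ with $\frac12r<\ell(P')\le r$, and
$\dist(x,P')\le r$. Both $P'$ and $Q_x$ lie in the cube $x+4rQ$, whose side
length is at most $8\ell(P')$ and equals $4N\ell(Q_x)$. Two applications
of~\eqref{eq-av2} prove the claim. Thus \eqref{eq-av1} holds for $Q_x$.

Now define
\[
 v(x)=\int_Qu(x+\rho(x)z)\,dz,\qquad x\in2^NQ.
\]
The function $(x,r)\mapsto\int_Qu(x+rz)\,dz$ is continuously differentiable
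for $r>0$. Hence $v$ is Lipschitz and, since $\int_Qz\,dz=0$,
\[
 Dv(x)=X_{Q_x}+\biggl(\int_Q\bigl(Du(x+\rho(x)z)-X_{Q_x}\bigr)z\,dz\biggr)
 \otimes\nabla\rho(x)\qquad\text{a.e.}
\]
From \eqref{eq-av1} and~\eqref{eq-morrey} we obtain
\begin{equation}\label{eq-v}
 \gap Dv\le k:=1+\frac{C\Lambda^2}{N}\qquad\text{and}\qquad|v-u|\le C\rho.
\end{equation}
For $1\le j\le N$, let $g_j(x)=u(0)+(X_{2^jQ}-SX_{2^jQ})x$. By
\eqref{eq-av3} and~\eqref{eq-av1}, we have $|SX_{2^jQ}|\le C$ and
$|Dg_j|\le CN$. Using also \eqref{eq-morrey} and~\eqref{eq-v}, we get
$|v-g_j|\le C2^j$ on $2^jQ$. Lemma~\ref{lem-local} therefore applies with
$b=b(n)$, and gives
\begin{equation}\label{eq-expv}
 \int_Qe^{\theta_1\Div v}\,dx\le e^{CN},\qquad\text{where }
 \theta_1=\frac{1-1/N}{k+8b/N}<1.
\end{equation}

\emph{Step 4. Conclusion.}
If $P\in\Sc$ and $\ell(P)\ge\eps$, then the divergence theorem,
\eqref{eq-rho} and~\eqref{eq-v} show that
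\[
 \biggl|\fint_P\Div v\,dx-\tr X_P\biggr|
 \le\frac1{|P|}\int_{\partial P}|v-u|\,dS\le C.
\]
We use Jensen's inequality in each such cube, sum using~\eqref{eq-expv}, and
let $\eps\to0$. This yields
\[
 \sum_{P\in\Sc}|P|e^{\theta_1\tr X_P}\le e^{CN}.
\]
Let $\theta=(1-1/N)\theta_1$ and $p=n\theta/\de$. By \eqref{eq-lin2}
and~\eqref{eq-av1}, every $P\in\Sc$ satisfies
$\log|A_P|\le\de(\frac1n\tr X_P+C)$, and thus $|A_P|^p\le Ce^{\theta\tr X_P}$.
H\"older's inequality and~\eqref{eq-small} now give
\[
 \sum_{P\in\Sc}|P|\,|A_P|^p
 \le C\biggl(\sum_{P\in\Sc}|P|e^{\theta_1\tr X_P}\biggr)^{1-1/N}
 \biggl(\sum_{P\in\Sc}|P|\biggr)^{1/N}\le e^{(C-c\Lambda)N}.
\]
On the other hand, $|A_Q|^p\ge(1-C\de)^{n/\de}\ge c$. Choosing
$\Lambda=\Lambda(n)$ large enough, we obtain~\eqref{eq-stop}. Finally,
$\theta\ge1-C\Lambda^2/N$, which is the required bound for $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
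The upper bound follows from Example~\ref{ex-radial} below. For the lower
bound we may assume that $\de=\log H$ is small, since otherwise it becomes
trivial upon increasing $C$. Let $f$ be quasiconformal in $\Omega$ with
$H(f)\le H$, and let $N$ and $p$ be as in Lemma~\ref{lem-stop}. By
Proposition~\ref{prop-stab}, every point in $\Omega$ is the centre of a cube
$Q$ which satisfies the assumptions of that lemma. All subcubes of $Q$ then
satisfy them as well.

Let $\Sc_0=\{Q\}$, and let $\Sc_{j+1}$ be the family obtained by applying
Lemma~\ref{lem-stop} to each cube in $\Sc_j$. By~\eqref{eq-stop},
\[
 \sum_{P\in\Sc_j}|P|\le2^{-j}|Q|\qquad\text{and}\qquad
 \sum_{P\in\Sc_j}|P|\,|A_P|^p\le2^{-j}|Q|\,|A_Q|^p.
\]
Thus for a.e.\ $x\in Q$ there is a last generation containing a cube
$P\ni x$, and $|Df(x)|\le2|A_P|$. Hence
\[
 \int_Q|Df|^p\,dx\le2^p\sum_{j=0}^\infty\sum_{P\in\Sc_j}|P|\,|A_P|^p
 \le2^{p+1}|Q|\,|A_Q|^p<\infty.
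\]
So $p(n,H)\ge p$, and it remains to note that $\de\le H-1$.
\end{proof}

\section{Sharpness of the estimates}\label{sect-sharp}

The first example gives the upper bound in Theorem~\ref{thm-main} and the last
part of Theorem~\ref{thm-flow}.

\begin{example}\label{ex-radial}
Let $\alpha=H$ or $\alpha=1/H$, and consider the radial stretching
$f(x)=|x|^{\alpha-1}x$. Then $H(f)=H$ and $J_f=\alpha|x|^{n(\alpha-1)}$.

To see that $f\in\F(H)$, choose $\varphi_j\in C_0^\infty(\R)$ with
$|\varphi_j'|\le\log H$ and $\varphi_j(t)=t\log\alpha$ for $|t|\le j$. The
field $v(x)=\varphi_j(\log|x|)x$ is smooth with compact support, and
\[
 Dv(x)=\varphi_j(\log|x|)I+\varphi_j'(\log|x|)\frac{x\otimes x}{|x|^2}.
\]
Hence $\gap Dv\le\log H$. The time-one mapping of $v$ is a radial
homeomorphism which agrees with $f$ where $|{\log|x|}|\le j/H$. It therefore
converges locally uniformly to $f$ as $j\to\infty$.

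Taking $B=B(0,1)$ and $E=B(0,r)$ gives $|f(E)|/|f(B)|=(|E|/|B|)^\alpha$, so
both inequalities in~\eqref{eq-volume} can fail for $s<H$. For $\alpha=1/H$
we have $J_f\notin L^{H/(H-1)}_{\rm loc}$ and
$f\notin W^{1,nH/(H-1)}_{\rm loc}$. For $\alpha=H$ we have
$J_f^{-1/(H-1)}\notin L^1_{\rm loc}$, and thus $J_f$ is not an $A_H$ weight.
\end{example}

The second example shows that Theorem~\ref{thm-div} is sharp.

\begin{example}
Let $B$ be the unit ball, and let $v(x)=kx\log(1/|x|)$ in $B$ and $v=0$
outside. Then $\gap Dv=k$ and $\Div v=k(n\log(1/|x|)-1)$ in $B$. Hence
\[
 \fint_B\exp\biggl(\frac{\theta\Div v}{k}\biggr)\,dx
 =\frac{e^{-\theta}}{1-\theta}\qquad\text{for } 0<\theta<1,
\]
and the integral diverges for $\theta=1$.

Next, let $g$ be a periodic sawtooth function with $g'=\pm\frac12k$, let
$\eta\in C_0^\infty(B)$ with $0\le\eta\le1$, and put
$v(x)=\eps\eta(x)(g(x_1/\eps),\dots,g(x_n/\eps))$. Then
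$\gap Dv\le k+O(\eps)$. As first $\eps\to0$ and then $\eta\to\chi_B$, the
left-hand side of~\eqref{eq-div} tends to $(\cosh\frac12\theta)^n$. The
constant in~\eqref{eq-div} must therefore grow exponentially with $n$.
\end{example}

\end{document}
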